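\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\ }

\begin{document}

\title[Duality for quasi-linear equations of Schr\"odinger type]
{A duality principle for $W^{1,q}$-estimates for quasi-linear elliptic equations of Schr\"odinger type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35J92, 35J10; Secondary 35J25, 35B65}
\keywords{Schr\"odinger operator; $p$-Laplacian; gradient estimate; very weak solution; Picone inequality}

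\begin{abstract}
For a linear Schr\"odinger operator, the $W^{1,q}$-estimate is equivalent to the $W^{1,q'}$-estimate. We prove a nonlinear counterpart for the $p$-Laplacian with a potential, on domains with no boundary regularity beyond a Hardy inequality. An estimate at one exponent $s$ implies the estimate at all exponents between $s$ and an explicit dual exponent on the other side of $p$. Hardy potentials show that the formula for the dual exponent cannot be improved. As applications, we determine, up to one endpoint, the full range of $q$ in the nonlinear version of Shen's theorem for reverse H\"older potentials, and we obtain a nonlinear version of the Jerison--Kenig range in Lipschitz domains.
\end{abstract}

\maketitle

\section{\bf Introduction}

This paper concerns the exponents $q$ for which solutions of the $p$-Schr\"odinger equation
\begin{equation}\label{model}
-\dv(|Du|^{p-2}Du)+V|u|^{p-2}u=-\dv(|F|^{p-2}F)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
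\end{equation}
satisfy
\begin{equation}\label{CZ}
\|Du\|_{L^q(\Omega)}\le c\|F\|_{L^q(\Omega)}.
\end{equation}
Here $1<p<\infty$, $\Omega\subset\mr^n$ is a domain, $n\ge2$, and $V\ge0$. The case $q=p$ is the energy estimate. If $p=2$, the map $F\mapsto Du$ is linear and self-adjoint. Hence the endpoints $q_\pm$ of the admissible range satisfy
\begin{equation}\label{linear}
\frac1{q_-}-\frac12=\frac12-\frac1{q_+},
\end{equation}
whatever $\Omega$ and $V$ may be.

The classical linear theorems have this symmetry. Shen \cite{Sh} proved \eqref{CZ} in $\mr^n$ for $(\gamma^*)'\le q\le\gamma^*$ when $V$ is in the reverse H\"older class $\mathcal B_\gamma$, $\frac n2\le\gamma<n$; see also Auscher and Ben Ali \cite{AB}. Jerison and Kenig \cite{JK} proved it for $\frac32\le q\le3$ when $V=0$ and $\Omega$ is any bounded Lipschitz domain.

For $p\ne2$ the two halves of the range are understood very unequally. The theory for $q>p$ goes back to Iwaniec \cite{Iw}, DiBenedetto and Manfredi \cite{DM}, and Caffarelli and Peral \cite{CP}. Lee and Ok \cite{LO1,LO2} obtained the upper half $p\le q\le(p-1)\gamma^*$ of Shen's range, with small BMO coefficients and in Reifenberg flat domains. In \cite{LO2} they suggested $(p-1)(\gamma^*)'$ as a natural lower endpoint, and noted that the case $q<p$ was open even for $V=0$. Positive results for general $p$ are perturbative. They cover $q>p-\epsilon$ for a small $\epsilon$; see Iwaniec and Sbordone \cite{IS}, Lewis \cite{Le2}, and, for rough domains, Adimurthi and Phuc \cite{AP}. There is also an obstruction. Set
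\begin{equation}\label{qstar}
q_*:=\sup_{b>0}\Big(\frac1{1+b}+\frac{(p-1)b^{p-1}}{1+b^{p-1}}\Big).
\end{equation}
Then $q_*=1$ if $p=2$, and $\max\{1,p-1\}<q_*<p$ otherwise. Building on the convex integration of Colombo and Tione \cite{CT}, Schikorra \cite{Sc} showed that \eqref{CZ} fails in a disc for $\max\{1,p-1\}<q<q_*$.

Our aim is to show that duality survives in the nonlinear setting, in an asymmetric form. Define the \emph{dual exponent} $s^\dagger$ of $s\in(1,\infty)$ by
\begin{equation}\label{dagger}
\frac{q_*}{s^\dagger}+\frac{p-q_*}{s}=1.
\end{equation}
It lies on the other side of $p$, and $s^\dagger=s'$ if $p=2$. Our main result, Theorem~\ref{main}, says that an estimate at the exponent $s$ implies the estimate for all $q$ between $s$ and $s^\dagger$. The hypothesis is needed only for nonnegative solutions, and not for their gradients. In place of \eqref{linear} we obtain
\begin{equation}\label{twosided}
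\frac{p-q_*}{q_*}\Big(\frac1p-\frac1{q_+}\Big)\le\frac1{q_-}-\frac1p\le\frac{q_*}{p-q_*}\Big(\frac1p-\frac1{q_+}\Big).
\end{equation}
Each inequality becomes an equality for suitable $n$, $p\neq2$ and Hardy potentials. We deduce that the lower endpoint in the nonlinear Shen theorem is
$$
\max\{q_*,q_\gamma\},\qquad\text{where}\qquad\frac1{q_\gamma}:=\frac1n+\frac1{(p-1)\gamma'}.
$$
In general this differs from $(p-1)(\gamma^*)'$. We also deduce that \eqref{CZ} holds in every bounded Lipschitz domain for $\frac{(p+1)q_*}{q_*+1}\le q\le p+1$ when $V=0$.

We outline the proof. The substitute for self-adjointness is a generalized Picone inequality of Bobkov and Tanaka \cite{BT}, which arose in the study of $(p,q)$-Laplace equations. We observe that it holds precisely for exponents $t\ge q_*$. Thus the number \eqref{qstar}, found through interior oscillations, also governs the interaction of a solution with a positive supersolution $h$. Picone's inequality cannot be applied to $u$ itself, since the data are not controlled in $L^p$. We apply it to homogeneous solutions that approximate $u$ on Whitney balls, and show that the resulting fluxes almost cancel. This gives a weighted estimate for every $h$ (Proposition~\ref{weighted}). A nonlinear form of Rubio de Francia's iteration \cite{RF} then produces an $h$ adapted to $u$ or to the data.

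The approximation requires the interior estimate for the $p$-Laplacian for all $q>q_*$, about which Schikorra \cite{Sc} asked. Lacking a reference, we include a proof. It builds on the obstacle method of Ouyang, Spector and Stockdale \cite{OSS} and on the truncation argument of Agazzi et al.\ \cite{Ag}.

Section~\ref{secmain} contains the statements and Section~\ref{secpre} the auxiliary tools. Interior estimates are proved in Section~\ref{secint}. Solutions are compared with supersolutions in Section~\ref{seccomp}, and the main results are proved in Section~\ref{secproof}.

\section{\bf Main results}\label{secmain}

We write $J(\xi)=|\xi|^{p-2}\xi$ for scalars and vectors, $d(x)=\operatorname{dist}(x,\partial\Omega)$, and $(f)_B=\fint_Bf\,dx$. We put $\gamma^*=\frac{n\gamma}{n-\gamma}$ if $\gamma<n$ and $\gamma^*=\infty$ otherwise. The maximal operator is denoted by $M$. Let
$$
\cL u:=-\dv\big(a(x)J(Du)\big)+VJ(u),
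$$
where $a:\mr^n\to[\nu,L]$ is measurable, $0<\nu\le L$, and $V\ge0$.

\begin{definition}
Let $0<R\le\infty$. The coefficient $a$ is \emph{$(\delta,R)$-vanishing} if $\fint_B|a-(a)_B|\,dx\le\delta$ for all balls of radius at most $R$. The domain $\Omega$ is \emph{$(\delta,R)$-Reifenberg flat} if for each $y\in\partial\Omega$ and $r\le R$ there is a unit vector $e$ such that, within $B_r(y)$, it contains $\{(x-y)\cdot e>\delta r\}$ and is contained in $\{(x-y)\cdot e>-\delta r\}$.
\end{definition}

The boundary and the potential enter through a single length scale $\rho$.

\begin{definition}
Let $\max\{1,\frac np\}<\gamma\le\infty$ and $\Lambda\ge1$. A triple $(\Omega,V,\rho)$ is \emph{$(\gamma,\Lambda)$-admissible} if $\rho:\Omega\to(0,\infty)$ is $1$-Lipschitz, $\rho\le d$, and
\begin{align}
\Big(\fint_{B_{\rho(y)/2}(y)}V^\gamma dx\Big)^{1/\gamma}&\le\Lambda\rho(y)^{-p}&&\text{for } y\in\Omega,\label{Vcond}\\
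\int_\Omega|\varphi/\rho|^pdx&\le\Lambda\int_\Omega|D\varphi|^p+V|\varphi|^p\,dx&&\text{for }\varphi\in C_c^\infty(\Omega).\label{hardy}
\end{align}
\end{definition}

One example is $\rho=d$ and $V\le cd^{-p}$ on any domain with uniformly $p$-thick complement \cite{Le1}. Another is $V=cd^{-p}$, $c>0$, on any domain $\Omega\ne\mr^n$. A third is a reverse H\"older potential on $\mr^n$, with $\rho$ comparable to Shen's critical radius.

Put
$$
\cD u:=|Du|+|u|/\rho,\qquad X^q:=\{u\in W^{1,q}_{loc}(\Omega):\cD u\in L^q(\Omega)\},
$$
and $\underline q:=\max\{q_*,q_\gamma\}$, $\overline q:=(p-1)\gamma^*$. Then $\underline q<p<\overline q$, and $(\underline q,\overline q)=(q_*,\infty)$ if $\gamma=\infty$. We consider
\begin{equation}\label{eq}
\cL u=-\dv J(F)+\rho^{-1}J(g)\quad\text{in }\Omega.
\end{equation}
For $F,g\in L^p$ there is a unique solution in $X^p$, called the \emph{weak solution}. A distributional solution in $W^{1,q}_{loc}$, $q>\underline q$, is called \emph{very weak}. We say that \emph{the $L^q$-estimate holds} if the weak solution satisfies
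\begin{equation}\label{est}
\|\cD u\|_{L^q(\Omega)}\le c\,\big\||F|+|g|\big\|_{L^q(\Omega)}
\end{equation}
for all $F,g\in L^p\cap L^q$.

\begin{theorem}\label{main}
Let $1<s<\infty$, $s\ne p$, and let $q\in(\underline q,\overline q)$ lie strictly between $s$ and $s^\dagger$. There is $\delta=\delta(n,p,q,\gamma,\nu,L)>0$ with the following property. Let $(\Omega,V,\rho)$ be $(\gamma,\Lambda)$-admissible and let $a$ be $(\delta,\sup\rho)$-vanishing. Suppose that the weak solutions of \eqref{eq} satisfy
\begin{equation}\label{hyp}
\|u/\rho\|_{L^s(\Omega)}\le N\|g\|_{L^s(\Omega)}\qquad\text{whenever } F=0,\ \ 0\le g\in L^p\cap L^s.
\end{equation}
Then the $L^q$-estimate holds, with $c=c(n,p,q,s,\gamma,\nu,L,\Lambda,N)$.

If $q<p<s$, then \eqref{est} holds for every very weak solution $u\in X^q$ with $F,g\in L^q$. Such a solution is the weak solution if in addition $F,g\in L^p$.
\end{theorem}

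\begin{corollary}\label{cor}
Let $a\equiv1$ and let $(\Omega,V,\rho)$ be $(\infty,\Lambda)$-admissible. The set $I$ of all $q>q_*$ for which the $L^q$-estimate holds is an interval. Its endpoints $q_-\le p\le q_+$ satisfy \eqref{twosided}.
\end{corollary}

For Hardy potentials we can compute $I$. If $c_1>0$, the equation
$$
\chi(\lambda):=J(\lambda)\big((p-1)\lambda+n-p\big)=c_1
$$
has two roots $\lambda_-<0<\lambda_+$, and $\chi<c_1$ between them.

\begin{theorem}\label{thmhardy}
Let $a\equiv1$, $\Omega=\mr^n\setminus\{0\}$, $\rho=|x|$ and $V=c_1|x|^{-p}$. Then
$$
I=\{q>q_*:\ \lambda_-<1-n/q<\lambda_+\}.
$$
If $p<n\le2p-2$, there is $c_1$ for which $q_+<\infty$ and the first inequality in \eqref{twosided} is an equality. If $n=2$, $p\ne2$ and $3q_*\le2p$, which holds for $p$ near $2$, there is $c_1$ for which the second one is an equality.
\end{theorem}

Recall that $V\in\mathcal B_\gamma$ if $(\fint_BV^\gamma dx)^{1/\gamma}\le b_\gamma\fint_BV\,dx<\infty$ for all balls $B\subset\mr^n$.

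\begin{theorem}\label{thmshen}
Let $1<\gamma<\infty$, $\gamma\ge\frac np$ and $0\not\equiv V\in\mathcal B_\gamma$. Suppose that
$$
q_*<q<\infty\qquad\text{and}\qquad q_\gamma\le q\le(p-1)\gamma^*.
$$
There is $\delta=\delta(n,p,q,\gamma,b_\gamma,\nu,L)>0$ with the following property. Let $a$ be $(\delta,R)$-vanishing. Let either $\Omega=\mr^n$ and $R=\infty$, or $\Omega$ be bounded and $(\delta,R)$-Reifenberg flat. For $F\in L^p\cap L^q$, the finite energy solution of $\cL u=-\dv J(F)$ with zero boundary values satisfies
\begin{equation}\label{shenest}
\|Du\|_{L^q(\Omega)}+\mathbf 1_{\{q\le p\gamma\}}\|V^{1/p}u\|_{L^q(\Omega)}\le c\|F\|_{L^q(\Omega)}.
\end{equation}
Here $c$ depends only on $n,p,q,\gamma,b_\gamma,\nu,L$ and, in the bounded case, on $\operatorname{diam}(\Omega)/R$.

Conversely, let $\Omega=\mr^n$ and $a\equiv1$. If $q>\max\{1,p-1\}$ and $q\notin[\underline q,\overline q]$, then \eqref{CZ} fails for some $0\not\equiv V\in\mathcal B_\gamma$.
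\end{theorem}

\begin{theorem}\label{thmlip}
Let $\Omega$ be a bounded Lipschitz domain, $a\equiv1$, $\rho=d$ and $0\le V\le\Lambda d^{-p}$. Then the $L^q$-estimate holds for
$$
\frac{(p+1)q_*}{q_*+1}\le q\le p+1.
$$
\end{theorem}

\begin{remark}
For $p=2$ the last two theorems give the ranges of Shen and of Jerison and Kenig quoted above. For $p\ne2$ we do not decide the endpoint $q=q_*$, and we do not claim that Theorem~\ref{thmlip} is optimal. Potentials in $\mathcal B_\gamma$ with $\gamma<\frac np$, and the general nonlinearities $\mathbf a(x,\xi)$ of \cite{LO1}, are not treated.
\end{remark}

\section{Preliminaries}\label{secpre}

\subsection{The exponent $q_*$}
For $b>0$ let
$$
P_t(b):=(t-p+1)b^p-(p-t)b^{p-1}+tb+t-1.
$$
Then $P_t(b)=(1+b)(1+b^{p-1})(t-Q(b))$, where $Q$ is the function maximized in \eqref{qstar}. So $P_t\ge0$ if and only if $t\ge q_*$. The next lemma is the pointwise form of \cite[Theorem 1.8]{BT}.

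\begin{lemma}\label{picone}
If $t\ge q_*$, then for all $X,Y\in\mr^n$
$$
\mathcal P_t(X,Y):=(t-p+1)|X|^p+(p-t)J(X)\cdot Y-tJ(Y)\cdot X+(t-1)|Y|^p\ge0.
$$
\end{lemma}

\begin{proof}
The expression is affine in the cosine of the angle between $X$ and $Y$. So we may take $|Y|=1$ and $X=\pm bY$. For the minus sign it equals $P_t(b)$. For the plus sign it is nondecreasing in $t$. At $t=\max\{1,p-1\}$ it equals $b^{p-1}-(p-1)b+p-2$ if $p\ge2$, and $(2-p)b^p+(p-1)b^{p-1}-b$ if $p\le2$. Both are nonnegative by Young's inequality.
\end{proof}

For $\max\{1,p-1\}<q<p$ we write
\begin{equation}\label{abk}
\alpha=q-p+1,\qquad\beta=q-1,\qquad\kappa=p-q.
\end{equation}

\begin{lemma}\label{threshold}
If $q_*<q<p$, then $(\kappa/q)^p<(\alpha/\beta)^{p-2}$. If $p\ne2$ and $q=q_*$, equality holds.
\end{lemma}

\begin{proof}
At $b_0=\beta\kappa/(q\alpha)$ we have $P_q(b_0)=\beta/\alpha-b_0^{p-1}\kappa/q$. This gives the first claim. If $q=q_*$ and $p\neq2$, the supremum \eqref{qstar} is attained, so $P_q=P_q'=0$ at some $b>0$. Eliminating $b^{p-1}$ gives $(b+1)(q\alpha b-\beta\kappa)=0$. Hence $P_q(b_0)=0$.
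\end{proof}

\subsection{Whitney balls}\label{whitney}
Let $(\Omega,V,\rho)$ be admissible. Take a maximal disjoint family of balls $B_{\rho(x_j)/500}(x_j)$, and put $r_j=\rho(x_j)/100$, $B_j=B_{r_j}(x_j)$. The $B_j$ cover $\Omega$. The balls $50B_j$ have bounded overlap, and $\rho\approx r_j$ on $50B_j$. Fix a partition of unity $0\le\theta_j\in C_c^\infty(3B_j)$ with $\theta_j\ge1/c$ on $2B_j$ and $|D\theta_j|\le c/r_j$. For a nonnegative sequence $A=(A_j)$ put
$$
\|A\|_m:=\Big(\sum_j|B_j|A_j^m\Big)^{1/m}.
$$

The cut-offs $\sum_{j\le k}\theta_j$ show that $C_c^\infty(\Omega)$ is dense in $X^p$. By \eqref{Vcond} and Sobolev's inequality on each $B_j$,
\begin{equation}\label{Vu}
\|V^{1/p}u\|_{L^q(\Omega)}\le c\|\cD u\|_{L^q(\Omega)}\qquad\text{for }1\le q<p\gamma.
\end{equation}
Together with \eqref{hardy}, this gives existence, uniqueness and comparison of weak solutions. It also gives \eqref{est} for $q=p$, and continuous dependence in $X^p$ on data in $L^p$.

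On the balls $50B_j$ we use the classical local theory; see \cite{Se,Tr} and, for all $1<p<\infty$, \cite{PP}. Solutions of $\cL w=WJ(w)$ in $W^{1,p}$, with $|W|\le c\rho^{-p}$, satisfy Caccioppoli's inequality and the local $L^1$--$L^\infty$ bound. The nonnegative ones satisfy Harnack's inequality. Nonnegative supersolutions of $\cL$ satisfy the weak Harnack inequality. All constants are independent of $j$.

\subsection{A truncation lemma}
On a flat torus, let $\mathcal X$ and $\mathcal Y$ be the spaces of mean zero $L^2$ gradient fields and mean zero $L^2$ divergence-free fields, \emph{in either order}. They are orthogonal. The following lemma is a vector-valued variant of the decomposition in \cite{OSS}. It plays the role of the projection lemma in \cite{Ag}.

\begin{lemma}\label{balayage}
Let $(\xi,\eta)\in\mathcal X\times\mathcal Y$ and $\lambda>0$. There is $(\hat\xi,\hat\eta)\in\mathcal X\times\mathcal Y$ such that $\mu=\hat\xi-\hat\eta$ satisfies
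$$
|\mu|\le\lambda,\qquad(\hat\xi,\hat\eta)=(\xi,\eta)\ \text{ a.e. on }\{|\mu|<\lambda\},\qquad\int(\xi-\eta-\mu)\cdot\mu\,dx\ge0.
$$
\end{lemma}

\begin{proof}
Let $f=\xi-\eta$, and let the vector field $v_\epsilon$ minimize
$$
\int\tfrac12|Dv|^2+\lambda\sqrt{\epsilon^2+|v|^2}-f\cdot v\,dx.
$$
Since $f$ has mean zero, $v_\epsilon$ is bounded in $W^{1,2}$. It satisfies
$$
f+\Delta v_\epsilon=\mu_\epsilon:=\lambda v_\epsilon/\sqrt{\epsilon^2+|v_\epsilon|^2}.
$$
So it is bounded in $W^{2,2}$, and $\int(f-\mu_\epsilon)\cdot\mu_\epsilon=\int Dv_\epsilon:D\mu_\epsilon\ge0$. Along a subsequence we obtain limits $v\in W^{2,2}$ and $\mu=f+\Delta v$. They satisfy $|\mu|\le\lambda$, with equality on $\{v\ne0\}$, and $\int(f-\mu)\cdot\mu\ge0$ by lower semicontinuity.

Write $\Delta v=(\hat\xi-\xi)-(\hat\eta-\eta)$ according to $\mathcal X\oplus\mathcal Y$. The two components are $D\dv v$ and $\Delta v-D\dv v$. Both vanish a.e.\ on $\{v=0\}$.
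\end{proof}

\section{Interior gradient estimates}\label{secint}

\subsection{The $p$-Laplacian}

\begin{proposition}\label{whole}
Let $q_*<q\le p$. If $u\in W^{1,q}(\mr^n)$ has compact support, $f\in L^{q/(p-1)}(\mr^n)$ and $\dv(J(Du)-f)=0$, then
$$
\int|Du|^qdx\le c\int|f|^{\frac q{p-1}}dx.
$$
The constant is bounded for $q$ in compact subsets of $(q_*,p]$.
\end{proposition}

The proof uses an auxiliary function. Assume $1<q<p\le2$, recall \eqref{abk}, and put $c_0=\alpha\beta/q$. Then $0<c_0<\beta\le\alpha$. For $z=(\xi,\eta)\in\mr^n\times\mr^n$ and a unit vector $\omega$ define
$$
z_\sigma=(\xi_\sigma,\eta_\sigma):=(e^\sigma\xi,e^{(p-1)\sigma}\eta),\qquad k(\sigma):=(e^{\kappa\sigma}-1)/\kappa,
$$
$$
\phi_{\sigma,\omega}(z):=e^{-q\sigma}\big(\omega\cdot(\xi_\sigma-\eta_\sigma)-c_0\big)-k(\sigma)\,\xi\cdot\eta,
$$
$$
\Phi(z):=\sup\big\{\phi_{\sigma,\omega}(z):\ |\omega|=1,\ 0\le\sigma\le\log_+(\alpha/|\xi|)\big\}.
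$$

\begin{lemma}\label{bellman}
The function $\Phi$ has the following properties.
\begin{itemize}
\item[(a)] $\Phi(z)+c_0\ge|\xi-\eta|$.
\item[(b)] $\Phi(tz)+c_0\le t(\Phi(z)+c_0)$ for $t\ge1$.
\item[(c)] $\Phi$ is $1$-Lipschitz in $\xi$.
\item[(d)] If $|\xi-\eta|\le\alpha+\beta$ and $0<\tau\le1$, then
$$e^{-q\tau}\Phi(z_\tau)\le\Phi(z)+k(\tau)\,\xi\cdot\eta+c\tau^2|z|^2.$$
\end{itemize}
\end{lemma}

\begin{proof}
Taking $\sigma=0$ gives (a). Direct computation shows that
\begin{gather}
\phi_{\sigma+\tau,\omega}(z)=e^{-q\tau}\phi_{\sigma,\omega}(z_\tau)-k(\tau)\,\xi\cdot\eta,\label{cocycle}\\
\partial_\sigma\phi_{\sigma,\omega}(z)=e^{-q\sigma}X\cdot Y,\qquad X:=\alpha\omega-\xi_\sigma,\quad Y:=\beta\omega+\eta_\sigma.\notag
\end{gather}
If $\omega$ is optimal for the given $\sigma$, then $X+Y=\ell\omega$ with $\ell:=\alpha+\beta-|\xi_\sigma-\eta_\sigma|\le2\alpha$, and
\begin{equation}\label{XY}
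X\cdot Y=\ell X\cdot\omega-|X|^2,\qquad|X|^2=2\alpha X\cdot\omega+|\xi_\sigma|^2-\alpha^2.
\end{equation}

If $|\xi_\tau|\le\alpha$, then (d) follows from \eqref{cocycle}. Otherwise let $\tau_0=\log_+(\alpha/|\xi|)$ and $f(\sigma)=\max_\omega\phi_{\sigma,\omega}(z)$. Then $f(\tau_0)\le\Phi(z)$ and $f(\tau)=e^{-q\tau}\Phi(z_\tau)-k(\tau)\xi\cdot\eta$. By \eqref{XY}, a.e.\ on $(\tau_0,\tau)$ we have $f'\le0$ if $\ell\ge0$, and $f'\le\ell^2/4\le c\tau^2|z|^2$ if $\ell<0$. This proves (d).

The function $\Phi$ is locally Lipschitz on $\{\xi\ne0\}$. It is continuous everywhere, because $k(\sigma)|\xi|\le c|\xi|^{1-\kappa}$ for the $\sigma$ allowed in the supremum. So for (b) and (c) it suffices to show
\begin{equation}\label{diff}
z\cdot D\Phi-\Phi\le c_0\qquad\text{and}\qquad|D_\xi\Phi|\le1
\end{equation}
at points of differentiability with $\xi\ne0$. Let $(\sigma,\omega)$ be a maximizer at such a point. If $\sigma=0$, then $D\Phi=(\omega,-\omega)$ and \eqref{diff} is clear. Assume $\sigma>0$.

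Since $|\xi_\sigma|\le\alpha$, we have $X\cdot\omega\ge0$. Maximality gives $X\cdot Y\ge0$, with equality if $|\xi_\sigma|<\alpha$. If $|\xi_\sigma|=\alpha$, then $X\cdot Y=(\ell-2\alpha)X\cdot\omega\le0$. Thus $X\cdot Y=0$ in all cases, and so
$$|X|^2=\ell X\cdot\omega,\qquad|Y|^2=\ell Y\cdot\omega.$$
If $\ell<0$, then $X=0$ and $Y=\ell\omega$. This makes $\partial_\sigma\phi$ negative just to the left of $\sigma$, which is impossible. Therefore $\ell\ge0$ and $Y\cdot\omega\ge0$. It follows that
\begin{equation}\label{terminal}
\omega\cdot\eta_\sigma\ge-\beta,\qquad\xi_\sigma\cdot\eta_\sigma=\alpha Y\cdot\omega+\beta X\cdot\omega-\alpha\beta\ge-qc_0.
\end{equation}

For $z'$ near $z$, the value $\sigma+\log(|\xi|/|\xi'|)$ is allowed in the supremum. Since $\partial_\sigma\phi=0$, we get $D\Phi(z)=D\phi_{\sigma,\omega}(z)$. Using \eqref{terminal} and $k(\sigma)\le\sigma e^{\kappa\sigma}$,
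$$
z\cdot D\Phi-\Phi=c_0e^{-q\sigma}-k(\sigma)\,\xi\cdot\eta\le c_0(1+q\sigma)e^{-q\sigma}\le c_0.
$$

For $0\le\tau\le\sigma$ let $A(\tau)=e^{-\beta(\sigma-\tau)}\omega-k(\sigma-\tau)\eta_\tau$. Then
$$A(0)=D_\xi\Phi(z),\qquad A(\sigma)=\omega,\qquad A'=\beta A+\eta_\tau.$$
By maximality, \eqref{cocycle} and \eqref{terminal},
\begin{align*}
|\xi_\tau-\eta_\tau|-c_0\le\phi_{\sigma-\tau,\omega}(z_\tau)&=A\cdot\xi_\tau-e^{-q(\sigma-\tau)}(\omega\cdot\eta_\sigma+c_0)\\
&\le A\cdot\xi_\tau+\beta-c_0.
\end{align*}
Hence $A\cdot\eta_\tau\ge(1-|A|)|\xi_\tau-\eta_\tau|-\beta$. Where $|A|\ge1$, this gives $(|A|^2-1)'\ge-c(z,\sigma)(|A|^2-1)$. Since $|A(\sigma)|=1$, Gronwall's inequality excludes $|A(0)|>1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{whole}]
For $q$ close to $p$, the estimate holds with a uniform constant by \cite{IS}. So let $q<p$. By density we may assume that $u$ and the divergence-free field $S=J(Du)-f$ are smooth and compactly supported. Then $Du$ and $S$ have mean zero, and we regard them as fields on a large torus. In the first two steps we assume $p\le2$.

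\step{Step 1. The mean of $\Phi$ is nonnegative.}
Let $m_0\in[-c_0,0]$ be the infimum of $\fint\Phi(z)\,dx$ over $z=(\xi,\eta)\in\mathcal X\times\mathcal Y$. Given $z$, take $\hat z=(\hat\xi,\hat\eta)$ and $\mu$ from Lemma~\ref{balayage} with $\lambda=\alpha+\beta$. For $0<\tau\le1$ set
$$
z':=e^{(p-1)\tau}z+(e^\tau-e^{(p-1)\tau})(\hat\xi,0)\in\mathcal X\times\mathcal Y.
$$
We claim that a.e.
\begin{equation}\label{onestep}
\Phi(z')-e^{q\tau}\Phi(z)\le\tau\Big(\hat\xi\cdot\hat\eta-\frac\alpha\lambda(\xi-\eta-\mu)\cdot\mu\Big)+c\tau^2(1+|\hat z|^2).
\end{equation}
Where $|\mu|<\lambda$, we have $\hat z=z$ and $z'=z_\tau$, so this is (d). Where $|\mu|=\lambda$, properties (a)--(c) bound the left side by
$$
\tau\big(-\alpha|\xi-\eta|+\alpha\beta+(2-p)|\hat\xi|\big)+c\tau^2(1+|\hat\xi|).
$$
The bracket in \eqref{onestep} is at least $|\hat\xi|^2-\lambda|\hat\xi|-\alpha|\xi-\eta|+\alpha\lambda$. Since $\lambda+2-p=2\alpha$, this exceeds the last bracket by $(|\hat\xi|-\alpha)^2\ge0$. The claim follows.

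By orthogonality, $\fint\hat\xi\cdot\hat\eta=0$ and $\fint|\hat z|^2=\fint|\mu|^2\le\lambda^2$. Integrating \eqref{onestep} and taking the infimum over $z$ gives $m_0\le e^{q\tau}m_0+c\tau^2$. Letting $\tau\to0$, we find $m_0\ge0$.

\step{Step 2. A homogeneous function.}
Define
$$
\Phi_0(z):=\sup_{r>|\xi|/\alpha}\Big(|r^\beta\xi-r^\alpha\eta|-c_0r^q-\frac{r^{-\kappa}}\kappa\,\xi\cdot\eta\Big).
$$
It is locally bounded, continuous on $\{\xi\ne0\}$, and satisfies $\Phi_0(z_\sigma)=e^{q\sigma}\Phi_0(z)$. If $e^{-T}|\xi|<\alpha$, the substitution $r=e^{T-\sigma}$ gives
$$e^{qT}\Phi(z_{-T})\le\Phi_0(z)+\kappa^{-1}e^{-\kappa T}\xi\cdot\eta.$$
By Step 1, $\int\Phi_0(z)\,dx\ge0$ for all bounded $z\in\mathcal X\times\mathcal Y$.

For $m>0$ and $\xi\neq0$ we have $\Phi_0(\xi,mJ(\xi))=|\xi|^q\sup_{0<t\le\alpha}\max_\pm f_\pm(t)$, where
$$
f_\pm(t)=t^{-q}\big(\pm(t-mt^{p-1})-c_0-mt^p/\kappa\big).
$$
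Since $t^{q+1}f_\pm'=(\alpha\mp t)(\beta\pm mt^{p-1})$, the function $f_+$ is largest at $t=\alpha$, and $f_-$ is largest where $mt^{p-1}=\beta$. Both maxima are negative if
$$
\kappa\alpha^{2-p}/q<m<\beta^{2-p}(q/\kappa)^{p-1}.
$$
Such an $m$ exists by Lemma~\ref{threshold}.

\step{Step 3. Conclusion.}
If $p\le2$, put $\Psi(E,S)=\Phi_0(E,mS)$. If $p>2$, note from \eqref{qstar} that $q_*(p')=q_*(p)/(p-1)$. In that case construct $\Phi_0$ and $m$ for the pair $(p',\frac q{p-1})$, and put $\Psi(E,S)=\Phi_0(S,mE)$.

In both cases $\int\Psi(Du,S)\,dx\ge0$ and $\Psi(tE,t^{p-1}S)=t^q\Psi(E,S)$. Moreover, $\Psi$ is locally bounded, and it is continuous and negative near each point $(E,J(E))$ with $E\ne0$. Hence
$$
\Psi(E,S)\le-c^{-1}|E|^q+c\,|S-J(E)|^{\frac q{p-1}},
$$
with $c$ locally bounded in $q$ by continuity. Integration completes the proof.
\end{proof}

\subsection{Equations with coefficients and potentials}

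\begin{lemma}\label{local}
Let $\underline q<q_1\le q<\overline q$. There is $\delta=\delta(n,p,q_1,q,\gamma,\nu,L)>0$ with the following property. Let $a$ be $(\delta,1)$-vanishing and $\|V\|_{L^\gamma(B_1)}\le\Lambda$. Let $u\in W^{1,q_1}(B_1)$ solve $\cL u=-\dv J(F)+J(g)$ in $B_1$, and assume $F_0:=\||F|+|g|\|_{L^q(B_1)}<\infty$.
\begin{itemize}
\item[(i)] We have $\|u\|_{W^{1,q}(B_{1/2})}\le c\|u\|_{W^{1,1}(B_1)}+cF_0$.
\item[(ii)] For each $\epsilon>0$ there is $\epsilon'>0$, depending only on $\epsilon$ and the parameters, such that the following holds. If $\|u\|_{W^{1,q}(B_1)}\le1$ and $F_0\le\epsilon'$, then $\|u-w\|_{W^{1,1}(B_{1/2})}\le\epsilon$ for some solution $w\in W^{1,p}(B_{1/2})$ of $\cL w=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Decreasing $q_1$, we may assume $q_1<\min\{p,q\}$. In Steps 1 and 2 we assume that there is $r_0>0$ such that
\begin{equation}\label{apriori}
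\dv(aJ(Dv)-J(G))=0\ \text{ in }\mr^n\quad\Longrightarrow\quad\|Dv\|_{L^t}\le c\|G\|_{L^t}
\end{equation}
for all $t\in[q_1,p]$ and all $v\in W^{1,t}$ supported in a ball of radius $r_0$. For $a\equiv1$ this is Proposition~\ref{whole}. The general case is Step 3.

\step{Step 1. Higher integrability.}
For $\underline q<t<\overline q$, the definitions of $q_\gamma$ and $\overline q$ and the condition $\gamma>\max\{1,\frac np\}$ give
$$
\frac1\gamma+(p-1)\Big(\frac1t-\frac1n\Big)_+<\min\Big\{1,\frac{p-1}t+\frac1n\Big\}.
$$
By the H\"older and Sobolev inequalities, the map
\begin{equation}\label{gain}
u\mapsto VJ(u),\qquad W^{1,t}\to W^{-1,(t+2\sigma)/(p-1)},
\end{equation}
is therefore bounded and uniformly continuous on bounded sets. Here $\sigma>0$ is small and can be taken independent of $t\in[q_1,\max\{p,q\}]$. So we can move the lower order terms into the data and write $\dv(aJ(Du)-J(G))=0$.

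Let $t\in[q_1,p]$, $u\in W^{1,t}$ and $G\in L^t$. For a small ball $B$, apply \eqref{apriori} to $v=\zeta(u-(u)_{2B})$, where $\zeta$ is a cut-off between $B$ and $2B$ with $\zeta^{p-1}$ smooth. There are two error terms. The first is
$$
|J(Dv)-\zeta^{p-1}J(Du)|\le\epsilon|Dv|^{p-1}+c(\epsilon)|(u-(u)_{2B})D\zeta|^{p-1}.
$$
The second is $D\zeta^{p-1}\cdot(aJ(Du)-J(G))$. It has mean zero, and so is the divergence of a field supported in $2B$. We estimate these terms by the Sobolev--Poincar\'e inequality and by its dual. This gives
$$
\fint_B|Du|^tdx\le c\Big(\fint_{2B}|Du|^{\theta t}dx\Big)^{1/\theta}+c\fint_{2B}|G|^tdx,
$$
with $\theta<1$ and $c$ independent of $t$. We run the usual proof of Gehring's lemma \cite[Section 6.4]{Gi}, stopping the integration over levels at height $K$. For concentric balls $B''\Subset B'$ it yields
\begin{equation}\label{gehring}
\begin{split}
\int_{B''}|Du|^t\min\{|Du|,K\}^{2\sigma}dx&\le c\big\||Du|+|G|\big\|_{L^t(B')}^{t+2\sigma}\\
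&\quad+c\int_{B'}|G|^t\min\{|G|,K\}^{2\sigma}dx
\end{split}
\end{equation}
for all sufficiently small $\sigma$, uniformly in $t$ and $K$.

Letting $K\to\infty$ and using \eqref{gain}, we raise the exponent from $q_1$ to $\min\{p,q\}$ in finitely many steps. Above $p$ we replace \eqref{gehring} by the interior Calder\'on--Zygmund estimate \cite[Theorems 3.3 and 3.4]{LO1}. By scaling and covering,
$$
\|u\|_{W^{1,q}(B_r)}\le c(r'-r)^{-c}\big(\|u\|_{W^{1,q_1}(B_{r'})}+F_0\big)\qquad\text{for }\tfrac12\le r<r'<1.
$$
Interpolating $L^{q_1}$ between $L^1$ and $L^q$ and using the iteration lemma \cite[Lemma 6.1]{Gi}, we obtain (i).

\step{Step 2. Approximation.}
Suppose that (ii) fails along operators $\cL_k$ and solutions $u_k$ with $F_0\to0$. Call a sequence $(v_k)$ \emph{$t$-approximate} on a ball if it is bounded in $W^{1,t}$ and $\cL_kv_k\to0$ in $W^{-1,t/(p-1)}$ there. Then $(u_k)$ is $q_1$-approximate on $B_1$.

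Let $(v_k)$ be $t$-approximate on $B'$, with $t\in[q_1,p]$. By \eqref{gain} we may choose the data $G_k$ so that $|G_k|\le G_k'+G_k''$, where $G_k'$ is bounded in $L^{t+2\sigma}$ and $G_k''\to0$ in $L^t$. If $K_k\to\infty$ slowly enough, the right side of \eqref{gehring} stays bounded. So on $B''$ the fields
$$E_k=Dv_k\mathbf 1_{\{|Dv_k|\le K_k\}}$$
are bounded in $L^{t+2\sigma}$, and $Dv_k-E_k\to0$ in $L^t$.

Let $D\tilde v_k$ be the gradient part of $E_k$ in the Helmholtz decomposition on $B''$, with $(\tilde v_k)_{B''}=(v_k)_{B''}$. Then $\tilde v_k$ is bounded in $W^{1,t+2\sigma}$, and $\tilde v_k-v_k\to0$ in $W^{1,t}$. Thus $\cL_k\tilde v_k$ tends to zero in $W^{-1,t/(p-1)}$ and is bounded in $W^{-1,(t+2\sigma)/(p-1)}$. By interpolation, $(\tilde v_k)$ is $(t+\sigma)$-approximate on $B''$.

After finitely many steps we have a $p$-approximate sequence $(v_k)$ on $B_{1/2}$ with $v_k-u_k\to0$ in $W^{1,1}$. Let $w_k\in v_k+W_0^{1,p}(B_{1/2})$ solve $\cL_kw_k=0$. The $w_k$ are bounded in $W^{1,p}$. Testing with $w_k-v_k$ and using monotonicity gives $w_k-v_k\to0$ in $W^{1,p}$. This is a contradiction.

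\step{Step 3. Proof of \eqref{apriori}.}
Fix $q_*<t_1<t_2<q_1$ and write $\mathcal Mf=M(|f|^{t_2})^{1/t_2}$. On a ball $B$ of radius at most $1$,
$$
(a)_B\dv J(Dv)=\dv\big(J(G)+((a)_B-a)J(Dv)\big).
$$
We already know (ii) for $a\equiv1$, $V=0$ and the exponent $t_1$. We apply it after scaling, and take $w=0$ when the data are not small. By H\"older's inequality, we get a $p$-harmonic $w$ in $\frac12B$ with
$$
\fint_{\frac12B}|Dv-Dw|\,dx\le\big(\epsilon+c(\epsilon)\delta^{\vartheta}\big)\mathcal M(Dv)(x)+c(\epsilon)\mathcal MG(x),\qquad x\in B,
$$
for some $\vartheta>0$. By the $C^{1,\vartheta}$-estimate for $w$, the mean oscillation of $Dv$ on $\theta B$, $\theta<\frac14$, is at most $c\theta^{-n}$ times the right side, plus $c\theta^\vartheta\mathcal M(Dv)(x)$.

On a ball of radius larger than $\theta$ containing $x$, the support condition bounds the mean of $|Dv|$ by $(r_0/\theta)^{n/t_2'}\mathcal M(Dv)(x)$. Given $\epsilon_0>0$, we choose $\theta$, then $\epsilon$, then $\delta$ and $r_0$, and obtain
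$$
(Dv)^\#\le\epsilon_0\mathcal M(Dv)+c\,\mathcal MG
$$
for the sharp maximal function. For small $\epsilon_0$, the Fefferman--Stein inequality gives \eqref{apriori}, as in \cite{Iw}.
\end{proof}

\section{Comparison with positive supersolutions}\label{seccomp}

In this section $(\Omega,V,\rho)$ is admissible, $q\in(\underline q,\overline q)$, and $a$ is $(\delta,\sup\rho)$-vanishing with $\delta$ from Lemma~\ref{local}. Let $u\in W^{1,q}_{loc}$ solve \eqref{eq} with $F,g\in L^q_{loc}$. With the balls of Section~\ref{whitney}, put
$$
Z_j=\fint_{B_j}\cD u\,dx,\quad U_j=\Big(\fint_{8B_j}(\cD u)^qdx\Big)^{\frac1q},\quad F_j=\Big(\fint_{16B_j}(|F|+|g|)^qdx\Big)^{\frac1q}.
$$
We write $Z$, $U$ and $\mathbf F$ for these sequences. By Lemma~\ref{local}(i),
\begin{equation}\label{UZ}
U_j\le cF_j+c\sum_{k:\,B_k\cap16B_j\ne\emptyset}Z_k.
\end{equation}
We consider positive functions $h\in W^{1,p}_{loc}(\Omega)$ with
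\begin{equation}\label{super}
\cL h=Wh^{p-1},\qquad W_0^{-1}\le\rho^pW\le W_0,
\end{equation}
and put $H_j=\fint_{B_j}h/\rho\,dx$. By the inequalities of Harnack and Caccioppoli,
\begin{equation}\label{harnack}
h\approx r_jH_j\ \text{ on }20B_j,\qquad\fint_{3B_j}|Dh|^pdx\le cH_j^p.
\end{equation}

The following weighted estimate is the core of the paper.

\begin{proposition}\label{weighted}
Let $t>q_*$ and let $h$ satisfy \eqref{super}. If
\begin{equation}\label{finite}
\sum_j|B_j|H_j^p(Z_j/H_j)^{\min\{t,p\}}<\infty,
\end{equation}
then, with $c=c(n,p,q,t,\gamma,\nu,L,\Lambda,W_0)$,
\begin{equation}\label{west}
\sum_j|B_j|\,U_j^tH_j^{p-t}\le c\sum_j|B_j|\,F_j^tH_j^{p-t}.
\end{equation}
\end{proposition}

\begin{proof}
Assume that the right side is finite. Let $\psi(v)=v^{t-p}$ if $t\le p$, and $\psi(v)=\min\{v,K\}^{t-p}$ if $t>p$. Put
$$
\varphi(v)=v^p\psi(v),\qquad[A]:=\sum_j|B_j|H_j^p\varphi(A_j/H_j).
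$$
The function $\varphi$ is doubling and $\varphi(v)/v$ is increasing. No constant below depends on $K$. By \eqref{UZ}, \eqref{harnack} and \eqref{finite},
\begin{equation}\label{UZ2}
[U]\le c[Z]+c[\mathbf F]<\infty.
\end{equation}
It suffices to prove $[U]\le c[\mathbf F]$ and let $K\to\infty$.

\step{Step 1. Local solutions.}
Fix $\epsilon\in(0,1)$. For each $j$ there is a solution $w_j\in W^{1,p}(4B_j)$ of $\cL w_j=0$ such that
\begin{gather}
\fint_{4B_j}\cD(u-w_j)\,dx\le e_j:=\epsilon U_j+c(\epsilon)F_j,\label{close}\\
\sup_{3B_j}|w_j|/r_j+\Big(\fint_{3B_j}|Dw_j|^pdx\Big)^{1/p}\le cU_j,\label{bounded}
\end{gather}
where $c$ does not depend on $\epsilon$. Indeed, if $F_j/U_j$ is small enough, we apply Lemma~\ref{local}(ii) on $8B_j$, and then the local estimates for $w_j$. Otherwise we take $w_j=0$. The local estimates also give
\begin{equation}\label{Zw}
Z_j\le c\fint_{2B_j}|w_j|/r_j\,dx+ce_j.
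\end{equation}

\step{Step 2. The Picone flux.}
With $v_j=|w_j|/h$, define on $4B_j$
$$
\Xi_j:=a\big(\psi(v_j)\,w_jJ(Dw_j)-\varphi(v_j)\,hJ(Dh)\big).
$$
Since $t>p-1$, this is a continuous function of $(w_j,Dw_j)$, equal to zero where $w_j=0$. We claim that
\begin{equation}\label{flux}
\int\theta_j\varphi(v_j)Wh^p\,dx\le-\int\Xi_j\cdot D\theta_j\,dx.
\end{equation}

First replace $\psi(v)$ by $\psi(\max\{v,\tau\})$ with $\tau>0$, and change $\varphi$ accordingly. Test the equation of $w_j$ with $\theta_j\psi(v_j)w_j$, test \eqref{super} with $\theta_j\varphi(v_j)h$, and subtract. The terms containing $V$ cancel, because $\psi(v_j)|w_j|^p=\varphi(v_j)h^p$. Thus the right side of \eqref{flux} exceeds the left side by
$$
\int\theta_ja\Big(J(Dw_j)\cdot D\big(\psi(v_j)w_j\big)-J(Dh)\cdot D\big(\varphi(v_j)h\big)\Big)dx.
$$
The bracket equals $\psi(v_j)\mathcal P_{\tilde t}(Dw_j,\frac{w_j}hDh)$, where $\tilde t=p$ on the set where $\psi$ is truncated and $\tilde t=t$ elsewhere. It is nonnegative by Lemma~\ref{picone}. Letting $\tau\to0$ gives \eqref{flux} by dominated convergence.

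\step{Step 3. Cancellation of neighboring fluxes.}
Suppose that $O=3B_j\cap3B_k\ne\emptyset$, and let $S=U_j+U_k>0$. We claim that, for some $\vartheta=\vartheta(p,t)\in(0,1]$,
\begin{equation}\label{mismatch}
\frac1{r_j}\int_O|\Xi_j-\Xi_k|\,dx\le c|B_j|H_j^p\varphi(S/H_j)\,\lambda^\vartheta,\qquad\lambda:=\min\Big\{1,\frac{e_j+e_k}S\Big\}.
\end{equation}

We take norms on $O$ with respect to $dx/|B_j|$. By \eqref{close}, \eqref{bounded} and interpolation,
$$
\|w_j-w_k\|_{L^p}\le cr_jS\lambda^{1/p},\qquad\|J(Dw_j)-J(Dw_k)\|_{L^1}\le cS^{p-1}\lambda^{\vartheta}.
$$
The quotients $w_j/h$ and $w_k/h$ lie in $[-v_0,v_0]$ with $v_0=cS/H_j$. On this interval, each of the functions $f(v)=v\psi(|v|)$ and $f(v)=\varphi(|v|)$ satisfies
$$
|f(v)-f(v')|\le cf(v_0)\big(|v-v'|/v_0\big)^{\min\{1,t-p+1\}}.
$$
Also $v_0\psi(v_0)S^{p-1}\approx\varphi(v_0)H_j^{p-1}$. Now \eqref{mismatch} follows from H\"older's inequality, \eqref{harnack} and \eqref{bounded}. In the same way,
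\begin{equation}\label{size}
\frac1{r_j}\int_{3B_j}|\Xi_j|\,dx\le c|B_j|H_j^p\varphi(U_j/H_j).
\end{equation}

\step{Step 4. Summation.}
By \eqref{size} and \eqref{UZ2}, the sums below converge absolutely. Since $\sum_j\theta_j=1$ and $\sum_jD\theta_j=0$,
$$
\sum_j\int\Xi_j\cdot D\theta_j\,dx=\sum_{j,k}\int\theta_k(\Xi_j-\Xi_k)\cdot D\theta_j\,dx.
$$
In \eqref{mismatch}, either $\lambda\le2\epsilon$ or $S\le c(\epsilon)(F_j+F_k)$. So \eqref{flux} and \eqref{super} give
$$
\sum_j|B_j|H_j^p\fint_{2B_j}\varphi(v_j)\,dx\le c\epsilon^\vartheta[U]+c(\epsilon)[\mathbf F].
$$
The properties of $\varphi$ imply $\varphi(\fint v_j)\le c\fint\varphi(v_j)$ and $[(e_j)]\le c\epsilon[U]+c(\epsilon)[\mathbf F]$. Hence \eqref{Zw} yields $[Z]\le c\epsilon^\vartheta[U]+c(\epsilon)[\mathbf F]$. We insert this in \eqref{UZ2} and take $\epsilon$ small.
\end{proof}

The hypothesis \eqref{hyp} is used only to construct supersolutions.

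\begin{lemma}\label{rubio}
Assume \eqref{hyp}. Let $G=(G_j)$ be nonnegative, finitely supported and not zero. There is $h$ satisfying \eqref{super} such that
$$
G_j\le cH_j\ \text{ for all }j,\qquad\|H\|_m\le c\|G\|_m\ \text{ for }m\in\{p,s\}.
$$
The constants $c$ and $W_0$ do not depend on $G$.
\end{lemma}

\begin{proof}
For $0\le g\in L^p$ let $Tg=v/\rho$, where $v\in X^p$ solves $\cL v=g^{p-1}/\rho$. The map $T$ is order preserving and continuous on $L^p$. For some $N'$ we have $\|Tg\|_{L^m}\le N'\|g\|_{L^m}$ for $m\in\{p,s\}$. Let $g_0=\sum_jG_j\mathbf 1_{B_j}$, and define
$$
f_0=0,\qquad f_{k+1}=T\Big(g_0+\frac{f_k}{2N'}\Big).
$$
The $f_k$ increase, and $\|f_k\|_{L^m}\le2N'\|g_0\|_{L^m}$. So $\rho f_k$ converges in $X^p$ to a solution of
$$
\cL h=\frac1\rho\Big(g_0+\frac h{2N'\rho}\Big)^{p-1},
$$
and $\|H\|_m\le c\|G\|_m$. By the weak Harnack inequality, $h$ is locally bounded away from zero.

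Test the equation with $\zeta^ph^{1-p}$, where $\zeta$ is a cut-off between $B_j$ and $2B_j$. Young's inequality and \eqref{Vcond} give $\fint_{B_j}(r_jG_j/h)^{p-1}dx\le c$. Thus $r_jG_j\le ch$ on half of $B_j$, and then on all of $B_j$ by the weak Harnack inequality. This gives $G_j\le cH_j$ and $g_0\le ch/\rho$. The latter bound implies \eqref{super}.
\end{proof}

\section{$L^q$-estimates}\label{secproof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}
We may assume $q\ne p$. Take $\delta$ from Lemma~\ref{local} for the exponents $\min\{p,q\}$ and $\max\{p,q\}$. Then weak solutions with data in $L^q$ belong to $W^{1,q}_{loc}$. Define $t$ by
\begin{equation}\label{tdef}
\frac tq+\frac{p-t}s=1.
\end{equation}
As $q$ moves from $s^\dagger$ through $p$ to $s$, the number $t$ increases from $q_*$ through $p$ to $\infty$. To prove \eqref{est} it suffices to show $\|U\|_q\le c\|\mathbf F\|_q$.

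\step{Step 1. The case $q_*<t<p$.}
Let $U^k$ be the sequence $U$ with the terms $j>k$ replaced by zero. Apply Lemma~\ref{rubio} to $G=(U^k)^{q/s}$. Condition \eqref{finite} holds by H\"older's inequality, since $\|Z\|_p$ and $\|H\|_p$ are finite. By \eqref{west} and \eqref{tdef},
$$
\|U^k\|_q^q\le c\sum_j|B_j|U_j^tH_j^{p-t}\le c\|\mathbf F\|_q^t\|H\|_s^{p-t}\le c\|\mathbf F\|_q^t\|U^k\|_q^{q-t}.
$$
We divide and let $k\to\infty$.

Now let $q<p<s$, so that $t<p$, and let $u\in X^q$ be very weak. Then \eqref{finite} holds because $\|Z\|_q$ and $\|H\|_s$ are finite. So the same argument gives \eqref{est}. If the data are also in $L^p$, we take $G=U^k$ instead and obtain
$$\|U^k\|_p^p\le c\|\mathbf F\|_p^t\|U^k\|_p^{p-t}.$$
Hence $\|Z\|_p<\infty$. Lemma~\ref{local}(i) with the exponent $p$ then shows that $u\in X^p$.

\step{Step 2. The case $t>p$.}
By continuous dependence and Fatou's lemma, we may assume that the data have compact support in $\Omega$. Apply Lemma~\ref{rubio} to $G=\mathbf F^{q/s}$. Condition \eqref{finite} now reads $\|Z\|_p<\infty$. Since $H_j^{p-t}\le cG_j^{p-t}$, the right side of \eqref{west} is at most $c\|\mathbf F\|_q^q$. By \eqref{tdef} and H\"older's inequality,
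$$
\|U\|_q^t\le\|H\|_s^{t-p}\sum_j|B_j|U_j^tH_j^{p-t}\le c\|\mathbf F\|_q^{t-q}\|\mathbf F\|_q^q.
$$
This proves Theorem~\ref{main}.

In the corollary, $p\in I$, and each $s\in I$ satisfies \eqref{hyp}. So $I$ contains the open interval between $s$ and $s^\dagger$. By \eqref{dagger},
$$
\frac1{s^\dagger}-\frac1p=\frac{p-q_*}{q_*}\Big(\frac1p-\frac1s\Big).
$$
Letting $s\to q_+$ and $s\to q_-$ gives \eqref{twosided}.\qed

\subsection{Proof of Theorem~\ref{thmhardy}}
Let $\zeta\in C_c^\infty(\mr^n)$ equal $1$ near the origin. Since $\lambda_-<1-\frac np<\lambda_+$, the functions $\zeta|x|^{\lambda_+}$ and $(1-\zeta)|x|^{\lambda_-}$ belong to $X^p$. They solve \eqref{eq} with bounded data of compact support. Both are in $X^q$ only if $\lambda_-<1-\frac nq<\lambda_+$.

Conversely, let $q>q_*$ and choose $\epsilon>0$ with $\lambda_-<1-\frac nq\pm\epsilon<\lambda_+$. For $h=\exp f(\log|x|)$ we have
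$$
|x|^ph^{1-p}\cL h=c_1-\chi(f')-(J(f'))'.
$$
Let $f'$ pass from $1-\frac nq-\epsilon$ to $1-\frac nq+\epsilon$ on a long interval, so that $(J(f'))'$ is small. Then $h$ and its dilates satisfy \eqref{super}. For each $k$, a suitable dilate has
$$
H_j/H_k\approx(r_j/r_k)^{-n/q}D_{jk}^{\epsilon},\qquad D_{jk}:=\max\{r_j/r_k,r_k/r_j\}.
$$
For large $t\ge\max\{p,q\}$, estimate \eqref{west} therefore gives
$$
\big(|B_k|^{1/q}U_k\big)^t\le c\sum_j\big(|B_j|^{1/q}F_j\big)^tD_{jk}^{-1}.
$$
Raise this to the power $q/t\le1$ and sum over $k$. Each dyadic annulus meets a bounded number of the balls, so $\|U\|_q\le c\|\mathbf F\|_q$. This identifies $I$.

Now take \eqref{abk} with $q=q_*$ and $p\ne2$. If $n=2$, then
$$
\chi(\beta/q_*)=\alpha\beta^{p-1}/q_*^p,\qquad\chi(-\alpha/\kappa)=\beta\alpha^{p-1}/\kappa^p.
$$
These numbers are equal by Lemma~\ref{threshold}. Take $c_1$ to be their common value. If $3q_*\le2p$, then $I=(2(p-q_*),2q_*)$, which gives equality on the right of \eqref{twosided}.

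If $p<n\le2p-2$, let $m=\frac{n-p}{p-2}\in(0,1]$. By scaling the planar roots, we find $c_1$ with $\lambda_+=m\alpha/\kappa$ and $\lambda_-=-m\beta/q_*$. Here $p>2$. Considering $b\le1$ and $b\ge1$ in \eqref{qstar} shows that $q_*<p-\frac12$. Hence $\lambda_+<1$ and $q_+=n/(1-\lambda_+)<\infty$. Finally,
$$
q_*(1-\lambda_-)+\kappa(1-\lambda_+)=p+m(p-2)=n.
$$
This says that $q_-=q_+^\dagger$, which is equality on the left of \eqref{twosided}.\qed

\subsection{Proof of Theorem~\ref{thmshen}}
By the self-improvement of $\mathcal B_\gamma$, in proving \eqref{shenest} we may assume that $\gamma>\frac np$ and $\underline q<q<\overline q$. We may also replace the condition $q\le p\gamma$ by $q<p\gamma$. Since $s^\dagger\to q_*$ as $s\to\infty$, we can fix $s>p$ with $s^\dagger<q<s$. By Theorem~\ref{main} and \eqref{Vu}, it remains to find an admissible $\rho\le R$ for which \eqref{hyp} holds.

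\step{Step 1. The length scale.}
Following \cite{Sh}, let
$$
\Theta(x,r)=r^p(V)_{B_r(x)},\qquad\varrho_0(x)=\sup\{r:\Theta(x,r)\le1\}.
$$
The reverse H\"older inequality gives $\Theta(x,r)\le b_\gamma(r/r')^{p-n/\gamma}\Theta(x,r')$ for $r<r'$. As $V\,dx$ is doubling, $\Theta$ grows at most polynomially in $r$, and $\Theta(x,r)\approx\Theta(y,r)$ for $r\ge|x-y|$. Taking $r=K\varrho_0(y)+|x-y|$, we find $\vartheta>0$ such that
\begin{equation}\label{slow}
\varrho_0(x)\le cK^{-\vartheta}\big(K\varrho_0(y)+|x-y|\big)\qquad\text{for all large }K.
\end{equation}
In particular, the $1$-Lipschitz function $\varrho(x)=\inf_y(\varrho_0(y)+|x-y|)$ is comparable to $\varrho_0$. Put $\ell=\min\{\varrho,R\}$ and $\rho=\min\{\ell,d\}$. Then \eqref{Vcond} holds.

The Fefferman--Phong inequality \cite[Lemma 4.1]{LO1} on the balls $B_{\varrho_0(x)}(x)$ gives \eqref{hardy} with $\varrho$ in place of $\rho$. In a bounded Reifenberg flat domain we also have
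\begin{equation}\label{hardyd}
\|\varphi/d\|_{L^m}+\|\varphi/R\|_{L^m}\le c\|D\varphi\|_{L^m},\qquad\varphi\in C_c^\infty(\Omega),\quad1<m<\infty;
\end{equation}
see \cite{Le1,Ha}. So $(\Omega,V,\rho)$ is admissible, and $X^p$ is the usual energy space.

\step{Step 2. Proof of \eqref{hyp}.}
Let $\cL u=g^{p-1}/\rho$ with $g\ge0$, and extend all functions by zero. Fix $y\in\Omega$ and let
$$\omega(x)=\big(1+|x-y|/(K\varrho_0(y))\big)^{-n}.$$
By \eqref{slow}, $|D\omega|\le cK^{-\vartheta}\omega/\rho$. Test the equation with $\omega^pu$ and apply \eqref{hardy} to $\omega u$. For a fixed large $K$ the terms with $D\omega$ are absorbed, and
\begin{equation}\label{agmon}
\int\omega^p(\cD u)^pdx\le c\int\omega^pg^pdx\le c\,\ell(y)^nM(g^p)(y).
\end{equation}

Let $B=B_{\ell(y)/100}(y)$, and let $w\in u+W_0^{1,p}(\Omega\cap20B)$ solve
$$-\dv(aJ(Dw))=g^{p-1}/\rho.$$
By comparison, $0\le u\le w$. By \eqref{hardyd}, Poincar\'e's inequality and the Hahn--Banach theorem, the right side equals $-\dv J(G)$ with $\|G\|_{L^s}\le c\|g\|_{L^s(20B)}$. For small $\delta$, the local estimates \cite[Theorems 3.3 and 3.4]{LO1} and the energy estimate for $w$ give
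$$
\fint_{10B}|Dw|^sdx\le c\Big(\fint_{20B}|Du|^pdx\Big)^{s/p}+c\fint_{20B}g^sdx.
$$
We combine this with the pointwise Hardy inequality \cite{Ha}, Poincar\'e's inequality and \eqref{agmon}, and obtain
$$
\fint_B(u/\rho)^sdx\le\fint_B(w/\rho)^sdx\le c\,M(g^p)(y)^{s/p}+c\fint_{20B}g^sdx.
$$
Integration over $y\in\Omega$ gives \eqref{hyp}, since $s>p$.

\step{Step 3. Optimality.}
Let $q<q_*$ and $V\equiv1$. By \cite{Sc}, there are a compactly supported Lipschitz function $u$ and a compactly supported divergence-free field $S$ on $\mr^2$ for which
$$\int|J(Du)-S|^{\frac q{p-1}}dx\Big/\int|Du|^qdx$$
is arbitrarily small. Multiplying $u$ by $\zeta$ and $S$ by $\zeta^{p-1}$, where $\zeta$ is a slowly varying cut-off in the other variables, gives such pairs on $\mr^n$. Subtracting a disjoint translate, we arrange that $\int J(u)=0$. After the dilation $\epsilon u(\cdot/\epsilon)$, the term $VJ(u)$ is the divergence of a negligible field. So \eqref{CZ} fails.

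In the other cases take $V=|x|^{-\sigma}\in\mathcal B_\gamma$ with $\sigma$ slightly less than $n/\gamma$. Let $q>(p-1)\gamma^*$. The solution of $\cL u=0$ in $B_1$ with boundary value $1$ is radial and positive. Hence $|Du|^{p-1}\approx|x|^{1-\sigma}$, and $Du\notin L^q$. Extend $u$ to a compactly supported radial function, Lipschitz outside $B_1$, with $\int VJ(u)=0$. It solves \eqref{model} with $F$ bounded and compactly supported. So \eqref{CZ} fails.

Finally let $q<q_\gamma$. Then $q<n$ and $q<\frac{n(p-1)}{n-1}$, and we can choose $\sigma$ so that
$$\sigma+(p-1)(n/q-1)>n.$$
Suppose that \eqref{CZ} holds. By scaling, it holds uniformly for the potentials $\lambda V$, $\lambda>0$. Let $u_\lambda$ be the solution for $\lambda V$ and $F=D\zeta$, where $0\le\zeta\in C_c^\infty$ is radial and not zero. It is radial, so \eqref{CZ} gives $|u_\lambda|\le c|x|^{1-n/q}$. Thus the functions $VJ(u_\lambda)$ have a common integrable majorant near infinity.

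We must have $\int VJ(u_\lambda)=0$. Otherwise the equation gives $|Du_\lambda|^{p-1}\approx|x|^{1-n}$ at infinity, and $Du_\lambda\notin L^q$. Testing with $u_\lambda-\zeta$ shows that $Du_\lambda\to D\zeta$ in $L^p$ as $\lambda\to0$. By the decay bound, $u_\lambda\to\zeta$ in $W^{1,p}_{loc}$. Hence $\int V\zeta^{p-1}=0$, a contradiction.\qed

\subsection{Proof of Theorem~\ref{thmlip}}
We have $(p+1)^\dagger=\frac{(p+1)q_*}{q_*+1}$, so it suffices to prove \eqref{hyp} for some $s>p+1$. By comparison we may take $V=0$.

We use Savar\'e's translation argument \cite{Sa}. After scaling, let $\Omega$ coincide in $B_4$ with a Lipschitz epigraph $\{x_n>f(x')\}$ with $f(0)=0$. Let $w$ be $p$-harmonic in $\Omega\cap B_4$, vanish on and below the graph, and satisfy $\int_{B_4}|Dw|^p=1$. Put $w_\tau=w(\cdot-\tau e_n)$ for $0<\tau<1$. Take $\zeta\in C_c^\infty(B_3)$ with $0\le\zeta\le\frac12$ and $\zeta=\frac12$ on $B_2$.

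We compare the energy of $w$ with that of $w+\zeta(w_\tau-w)$. We use convexity, and the fact that $Dw_\tau=0$ on $S_\tau=B_2\cap\{0<x_n-f(x')<\tau\}$. This gives
$$
\Big(\frac12-\frac1{2^p}\Big)\int_{S_\tau}|Dw|^pdx\le\int\zeta\big(|Dw_\tau|^p-|Dw|^p\big)dx+c\tau\le c\tau.
$$
Boundary H\"older continuity and the interior gradient bound give $|Dw|\le cd^{\vartheta-1}$ in $\Omega\cap B_1$ for some $\vartheta\in(0,1)$. Summing over dyadic layers, we get
$$\int_{B_1}|Dw|^{s_1}dx\le c\qquad\text{for }p<s_1<p+\frac1{1-\vartheta}.$$

So homogeneous solutions satisfy a reverse H\"older inequality with an exponent $s_1>p+1$, at the boundary and in the interior. The comparison argument of \cite{CP}, carried out up to the boundary in \cite[Sections 5 and 6]{LO1}, turns this into \eqref{CZ} for all exponents $s\in(p,s_1)$. Finally, Hardy's inequality holds in $\Omega$ for every exponent. It bounds $\|u/d\|_{L^s}$ by $c\|Du\|_{L^s}$, and it lets us write $g^{p-1}/d=-\dv J(F)$ with $\|F\|_{L^s}\le c\|g\|_{L^s}$. This proves \eqref{hyp}.\qed

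\end{document}
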